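\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\M}{{\mathcal M}}
\newcommand{\Mb}{\overline{\mathcal M}}
\newcommand{\A}{{\mathcal A}}
\newcommand{\Sym}{{\rm Sym}^{2}}
\newcommand{\Fb}{\overline{\mathbb F}_{p}}
\newcommand{\tC}{\widetilde{C}}
\newcommand{\sect}[1]{\bigskip\noindent{\bf #1}\medskip}
\newcommand{\sub}[1]{\medskip\noindent{\it #1}}
\newcommand{\stat}[2]{\medskip\noindent{\bf #1} {\it #2}\medskip}
\newcommand{\pf}{\noindent{\it Proof.} }

\begin{document}

\begin{flushleft}
{\Large\bf Ekedahl--Oort types of smooth curves of large genus}
\end{flushleft}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\noindent
{\bf Abstract:}
We prove that in every characteristic $p>0$, each Ekedahl--Oort type of codimension at most $2g/3$ belongs to a smooth curve of genus $g$. If $g>r(r+1)/2$, then all types of $p$-rank $g-r$ occur. We also prove that for a fixed type and large $g$, every component of the corresponding stratum of the moduli space of curves is generically smooth of the expected codimension. Both results come from the leading term of the period of a product of abelian differentials around a thin handle.

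\sect{1. Introduction}

\noindent
Fix a prime $p$. Let $\M_g$ and $\A_g$ be the moduli stacks over $\Fb$ of smooth curves of genus $g$ and of principally polarized abelian varieties of dimension $g$. The $p$-torsion group schemes of such varieties are classified by their {\it Ekedahl--Oort types}, which are the strict partitions
$$
\mu=(\mu_1>\cdots>\mu_a>0),\qquad \mu_1\le g .
$$
A variety of type $\mu$ has $p$-rank $g-\mu_1$ and $a$-number $a$. By Oort \cite{O}, these varieties form a stratum $\A_g^{\mu}$ of codimension $|\mu|=\sum\mu_i$. Let $\M_g^{\mu}$ be its inverse image under the Torelli map. It is an open problem to decide when $\M_g^{\mu}$ is nonempty and to find its dimension (cf.\ \cite{P1,P2}). Some restriction is needed, since Ekedahl \cite{E} showed that the $a$-number $g$ does not occur when $g$ is large compared with $p$.

Faber--van der Geer \cite{FG} determined the dimension of the $p$-rank strata of $\M_g$. Glass--Pries \cite{GP} constructed families with $a$-number $2$ and $3$. Pries \cite{P1} treated the types $(2)$ and $(3)$, and the type $(2,1)$ for $p\ge5$. She also showed how a stratum of the expected dimension propagates to higher genus. Dimension bounds for some further strata are given by Dragutinovi\'c \cite{D}, and other types are known for special genera and primes, for example from abelian covers of the line \cite{S}. As far as we know, it was open whether a given type occurs in all large genera, and this was so even for a given $a$-number.

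In this paper we settle both parts of the problem when $g$ is large compared with $|\mu|$, uniformly in $p$. Theorem 3.4 shows that $\M_g^{\mu}$ has a component of codimension $|\mu|$ as soon as
$$
|\mu|\le 2g/3 \qquad\mbox{or}\qquad g>\mu_1(\mu_1+1)/2 .
$$
In particular, the $a$-number $a$ occurs in every genus $g>a(a+1)/2$. Theorem 4.4 shows that for $g\ge g_0(|\mu|)$, {\it all} components of $\M_g^{\mu}$ are generically smooth of codimension $|\mu|$. The locus of $a$-number at least $a$ then has the codimension $a(a+1)/2$ suggested by the random model of \cite{CEZ}. On the way we answer a question of \cite{P2} on the generic $a$-number in $p$-rank zero. We do not reach all types with $|\mu|\le 3g-3$, and our bound $g_0$ grows very quickly.

The method comes from Ichikawa's formula for the normalized Mumford form \cite[Theorem 3.4]{I}. He expands the Eichler integrals of products of abelian differentials in the Schottky parameters, and reads off from the leading terms that these products are independent modulo every prime. The conormal space of $\A_g^{\mu}$ consists of quadratic expressions in abelian differentials. We therefore attach Schottky handles to a curve of positive genus and use the same expansion. The main observation is that a general handle leaves the type unchanged and removes one quadratic relation. Over ${\mathbb C}$, the leading term in question is Fay's variational formula \cite{F}, which Codogni--Shepherd-Barron \cite{CS} applied to stable Schottky forms. Our inductions along the boundary follow \cite{AP,FG,P1}.

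\sect{2. Products of differentials}

\sub{2.1. Ekedahl--Oort type.}
Throughout, $k$ is an algebraically closed field containing $\Fb$. Let $A$ be a principally polarized abelian variety of dimension $h$ over $k$. Put $H=H^1_{\rm dR}(A)$, and let $L\subset H$ be the Hodge filtration. The operators $F$ and $V$ on $H$ are adjoint for the polarization, and
$$
{\rm Ker}\,F=VH=L,\qquad {\rm Ker}\,V=FH .
$$
They induce the Hasse--Witt operator on $H/L$ and the Cartier operator on $L$ respectively. There is a complete flag $H_0\subset\cdots\subset H_{2h}=H$ such that all $FH_i$ and $V^{-1}H_i$ belong to the flag. The {\it type} of $A$ is the partition whose parts are the numbers $h+1-i$, for those $1\le i\le h$ with $FH_i=FH_{i-1}$. We use the following facts (cf.\ \cite{EG,O,PWZ}).

\begin{itemize}
\item The type depends only on the local-local part of $A[p]$. If it is $(h)$, then $H$ has a basis $x,Fx,\dots,F^hx,Vx,\dots,V^{h-1}x$, and $V^hx$ is a nonzero multiple of $F^hx$. We denote this module by $H(h)$.
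\item The data $(H,F,V)$ give a smooth morphism from $\A_h$ to the stack ${\mathcal Z}_h$ of symplectic $F$-zips. This is a smooth quotient stack whose points are the types, and the point $\mu$ has codimension $|\mu|$. Hence $\A_h^{\mu}$ is smooth of pure codimension $|\mu|$.
\item Write $\mu\subset\nu$ if $\mu_i\le\nu_i$ for all $i$. Then the point $\nu$ lies in the closure of the point $\mu$.
\end{itemize}

The cotangent space of $\A_h$ at $A$ is $\Sym L$, and a tangent vector is a symmetric map $T:L\to H/L$. We use the same notation for principally quasi-polarized $p$-divisible groups.

\stat{Lemma 2.1.}{Consider a deformation of a principally quasi-polarized $p$-divisible group over a reduced complete local $k$-algebra. Assume that the $m$-th iterate of its Hasse--Witt operator has constant rank. Then the image $T$ of every tangent vector of the base annihilates
$$
(F^mH\cap L)\cdot{\rm Ker}(V^m|L)\subset\Sym L .
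$$}

\pf
The cokernel of this iterate is free because the base is reduced, and it stays free over $k[\varepsilon]$. Over $k[\varepsilon]$ the de Rham module is $H\otimes k[\varepsilon]$, the operator $F$ is constant, and the Hodge filtration is the graph $L_\varepsilon$ of $\varepsilon T$. Thus the quotient of $H\otimes k[\varepsilon]$ by $F^mH\otimes k[\varepsilon]+L_\varepsilon$ is free. This forces $T(F^mH\cap L)\subset(F^mH+L)/L$. The orthogonal complement of $F^mH+L$ is ${\rm Ker}(V^m|L)$. \ $\square$

\sub{2.2. Period around a handle.}
Let $W$ be a finite-dimensional space of rational differentials on a smooth, possibly disconnected curve $\tC$. For $Q=\sum c_{ij}\omega_i\omega_j\in\Sym W$, write $Q|_{\tC}$ for the corresponding quadratic differential, and put
$$
B_Q(P,P')=\sum c_{ij}\left(\omega_i(P)\omega_j(P')+\omega_i(P')\omega_j(P)\right).
$$
The values are taken in local coordinates at $P$ and $P'$.

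\stat{Lemma 2.2.}{If $Q\ne0$ and $Q|_{\tC}=0$, then $B_Q$ does not vanish identically on $\tC\times\tC$.}

\pf
The evaluations at points span $W^*$, and $B_Q$ is the polar form of the quadratic form $Q$ on $W^*$. If it vanishes, then $p=2$ and $Q=\omega^2$ for some $\omega\in W$. Then $Q|_{\tC}=0$ gives $\omega=0$. \ $\square$

\medskip
Let ${\mathcal O}$ be a complete discrete valuation ring with uniformizer $\pi$, and let $0\ne t\in\pi{\mathcal O}$. On the neck ${\mathcal O}[[z,z']]/(zz'-t)$, a section of the dualizing sheaf has the form
$$
\omega=\Bigl(\gamma+\sum_{i\ge1}(\alpha_iz^i+\beta_iz'^{\,i})\Bigr)\frac{dz}{z}.
$$
We call $\gamma$ its {\it residue}. For a quadratic differential $\psi=f\cdot(dz/z)^2$, let $\Psi(\psi)$ be the constant term of $f$ as a Laurent series in $z$. This is the Eichler integral of $\psi$ against $z\,\partial/\partial z$ around the neck. Let $P,P'$ be the two points over the node of the special fiber.

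\stat{Lemma 2.3.}{If $Q$ is a quadratic expression over ${\mathcal O}$ in sections whose residues lie in $t{\mathcal O}$, then
$$
t^{-1}\Psi(Q)\equiv-B_Q(P,P')\pmod{\pi}.
$$}

\pf
For two such sections $\omega,\omega^*$ we have
$$
\Psi(\omega\omega^*)=\gamma\gamma^*+\sum_{i\ge1}t^i(\alpha_i\beta_i^*+\alpha_i^*\beta_i).
$$
Since $dz/z=-dz'/z'$, we have $\omega(P)\equiv\alpha_1$ and $\omega(P')\equiv-\beta_1$ modulo $\pi$. \ $\square$

\sub{2.3. Transversal curves.}
Let $C$ be a stable curve over $k$ with normalization $\tC$. Its {\it type} $\mu$ is that of the Jacobian $J(\tC)$. Let $W(C)\subset H^0(\tC,\Omega)$ be the subspace killed by a power of the Cartier operator. It has dimension $\mu_1$, and it is the cotangent space of the local-local part of $J(\tC)[p^\infty]$.

Let $D(C)$ be the spectrum of the universal deformation ring in characteristic $p$ of this local-local part with its quasi-polarization. Its cotangent space is $\Sym W(C)$. In a deformation of $J(\tC)$, the connected part and the multiplicative part of the $p$-divisible group lift uniquely, and their quotient defines a map to $D(C)$. This map preserves types. It is formally smooth, since its codifferential is the inclusion of $\Sym W(C)$ in $\Sym H^0(\tC,\Omega)$. Hence the stratum of type $\mu$ in $D(C)$ is regular of codimension $|\mu|$. We denote its conormal space by
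$$
N(C)\subset\Sym W(C),\qquad \dim N(C)=|\mu| .
$$
It is also the conormal space of the Ekedahl--Oort stratum at $J(\tC)$.

For each node $e$ of $C$, let $P_e,P'_e\in\tC$ be the points over $e$. The universal deformation ring of $C$ is $R=R_0[[t_e]]$. Here $R_0$ is the deformation ring of $\tC$ with these marked points, and the family is obtained by plumbing with the equations $z_ez'_e=t_e$. The cotangent space of $R_0$ contains $H^0(\tC,\Omega^{\otimes2})$.

\stat{Proposition 2.4.}{There is a morphism $\rho:{\rm Spec}\,R\to D(C)$ with the following properties.

{\rm (1)} It preserves the type of every geometric point.

{\rm (2)} Its codifferential at the closed point is, with a fixed sign,
$$
\theta_C(Q)=Q|_{\tC}\pm\sum_eB_Q(P_e,P'_e)\,dt_e .
$$

{\rm (3)} Assume that $\theta_C$ is injective on $N(C)$. Then the inverse image $X$ of the stratum of type $\mu$ is regular of codimension $|\mu|$, with conormal space $\theta_C(N(C))$. Every geometric fiber over $X$ satisfies the same assumption as $C$.}

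\pf
The generalized Jacobian ${\mathcal J}$ of the universal deformation is semi-abelian over $R$. By \cite[Chapter II]{FC}, its Raynaud extension is an extension of a principally polarized abelian scheme ${\mathcal B}$ by a torus, and the special fiber of ${\mathcal B}$ is $J(\tC)$. As above, ${\mathcal B}$ gives a deformation ${\mathcal G}$ of the local-local part, and this defines $\rho$. The group ${\mathcal J}$ and its Raynaud extension have the same formal group. So the fibers of ${\mathcal J}$ and ${\mathcal G}$ at any geometric point have the same local-local part, which proves (1).

The cotangent module ${\mathcal W}$ of ${\mathcal G}$ is a direct summand of the module of sections of the relative dualizing sheaf, and it lifts $W(C)$. By functoriality and \cite[Chapter III, Section 9]{FC}, the Kodaira--Spencer map of ${\mathcal G}$ is the restriction to $\Sym{\mathcal W}$ of that of ${\mathcal J}$. The latter is the multiplication of differentials (cf.\ \cite{OS}), where the relative quadratic differentials are identified with the logarithmic $1$-forms on $R$. Restricting to $R_0$ gives the term $Q|_{\tC}$.

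The vector field $t_e\,\partial/\partial t_e$ reglues the $e$-th neck by $z_e\,\partial/\partial z_e$. So its pairing with a quadratic differential is $\pm\Psi$. Restrict to the arc $k[[t_e]]$ on which only $t_e$ varies. The residues of the elements of ${\mathcal W}$ are divisible by $t_e$ there, and Lemma 2.3 gives (2).

The first assertion of (3) is clear. At a geometric point of $X$ the fiber of ${\mathcal G}$ is local-local. So the fibers of ${\mathcal W}$ and of the Kodaira--Spencer map are the space $W$ and the map $\theta$ of the corresponding curve. The spaces $N$ are pulled back from the conormal bundle of an orbit in a presentation of ${\mathcal Z}_{\mu_1}$, so they form a subbundle of $\Sym{\mathcal W}$ over $X$. A map of vector bundles which is injective at the closed point is injective at every point. \ $\square$

\medskip
We call $C$ {\it transversal} if $\theta_C$ is injective on $N(C)$. For smooth $C$, this means that the Torelli map is transversal to $\A_g^{\mu}$ at $C$.

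\sect{3. Existence of curves}

\sub{3.1. Curves of $p$-rank zero.}
Our building blocks are curves of genus $n$ and type $(n)$.

\stat{Proposition 3.1.}{For $n\ge1$, the generic curve of every component of the $p$-rank zero locus in genus $n$ has $a$-number $1$. In particular, there is a smooth curve of genus $n$ and type $(n)$.}

\pf
The locus is nonempty by \cite[Theorem 2.3]{FG}, and the case $n=1$ is clear. Let $n\ge2$. By \cite[Proposition 3.4]{AP} and induction, the closure of a given component contains a curve $C=E\cup C'$ with one node. Here $E$ is a supersingular elliptic curve, $C'$ is smooth of genus $n-1$ and type $(n-1)$, and the attaching point is general on $C'$.

Let $\eta$ and $\eta'$ span the kernels of the Cartier operator on $E$ and $C'$. Neither vanishes at the node. By Proposition 2.4(2), the covectors $\theta_C(\eta^2)$, $\theta_C(\eta'^2)$ and $\theta_C(\eta\eta')$ are linearly independent.

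Let $Y\subset{\rm Spec}\,R$ be the reduced closed locus of $a$-number $2$. By Lemma 2.1 with $m=1$, these three covectors vanish on its tangent space. On the other hand, $Y$ contains the locus where the node persists and both components are non-ordinary, and this locus has codimension at most $3$. So $Y$ is regular, hence irreducible, and equals that locus. Therefore every smooth curve over ${\rm Spec}\,R$ has $a$-number at most $1$. \ $\square$

\sub{3.2. Hull of a type.}
Let $\mu$ be a strict partition with $a\ge1$ parts, and put $r=\mu_1$. Define
$$
X_0=0,\qquad X_{m+1}=X_m+\#\{i\mid\mu_i>X_m\}.
$$
Since the parts are distinct, $X_m\le r$, with equality for large $m$. Define $n_i$ by $X_{n_i-1}<\mu_i\le X_{n_i}$. Then
$$
X_m=\sum_i\min(m,n_i),\qquad \sum_in_i=r .
$$
The {\it hull} $\hat\mu$ of $\mu$ is the type of $H(n_1)\oplus\cdots\oplus H(n_a)$.

\stat{Proposition 3.2.}{We have $\mu\subset\hat\mu$ and $|\hat\mu|\le r(r+1)/2$. Moreover $|\hat\mu|\le|\mu|+a(a-1)/2$, and if $\mu\ne(1)$, then $|\hat\mu|+1\le3|\mu|/2$.}

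\pf
Put $H=\bigoplus H(n_i)$ and $e_m=\#\{i\mid n_i=m\}$. The subspace $F^{m+1}H$ has dimension $r-X_m$. For $m\ge1$, consider the member $U_m=F^mV^{-m}FH$ of the flag.

In a summand $H(n)$ with $n>m$, the space $V^{-m}FH(n)$ lies between $FH(n)$ and $FH(n)+VH(n)$. So this summand contributes $F^{m+1}H(n)$ to $U_m$. A summand with $n=m$ contributes the line $F^mH(m)$, and one with $n<m$ contributes nothing. Hence $U_m/F^{m+1}H$ has dimension $e_m$, and $FU_m=F^{m+2}H$. It follows that
$$
X_m,\ X_m-1,\ \dots,\ X_m-e_m+1
$$
are parts of $\hat\mu$. These are all the parts, since $H$ has $a$-number $a=\sum e_m$.

The partition $\mu$ also has exactly $e_m$ parts in the interval $(X_{m-1},X_m]$. Thus $\mu\subset\hat\mu$ and $\hat\mu_1=r$, which gives the first bound. Further,
$$
|\hat\mu|-|\mu|\le\sum_me_m(X_m-X_{m-1}-e_m)=\#\{(i,j)\mid n_i>n_j\}\le a(a-1)/2 .
$$
Put $u=e_1$ and $v=a-u$. The number of pairs above is at most $uv+v(v-1)/2$. Since $v$ parts of $\mu$ exceed $X_1=a$, we have
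$$
|\mu|\ge u(u+1)/2+v(u+v)+v(v+1)/2 .
$$
Therefore
$$
|\mu|-2(|\hat\mu|-|\mu|)\ge\left((u-v)^2+u+3v\right)/2 .
$$
The right side is at least $2$ unless $(u,v)=(1,0)$, that is, unless $\mu=(1)$. \ $\square$

\sub{3.3. Attaching handles.}
Gluing two smooth points $P,P'$ of a stable curve $C$ raises the genus by one. It changes neither the type nor $N(C)$, and it adds the term $\pm B_Q(P,P')\,dt$ to $\theta_C(Q)$. In the next two statements we allow extensions of the field $k$. This is harmless because the strata are of finite type over $\Fb$.

\stat{Proposition 3.3.}{If there is an irreducible transversal stable curve of genus $h$, then there is a smooth transversal curve of genus $h+1$ of the same type.}

\pf
Let $C$ be the given curve. For each node $e$ with $dt_e\in\theta_C(N(C))$, let $Q_e$ be the unique element of $N(C)$ with $\theta_C(Q_e)=dt_e$. Then $Q_e|_{\tC}=0$. Since $\tC$ is irreducible, Lemma 2.2 gives distinct smooth points $P,P'$ with $B_{Q_e}(P,P')\ne0$ for all these $e$.

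Glue $P$ to $P'$, and call the result $C'$ and the new parameter $t$. Then $C'$ is transversal. The space $\theta_{C'}(N(C))$ does not contain $dt$, because $\theta_C$ is injective on $N(C)$. It contains no $dt_e$ either, by the choice of $P,P'$. So none of the parameters $t,t_e$ vanishes identically on the regular local scheme $X$ of Proposition 2.4(3). The geometric generic fiber over $X$ is the required curve. \ $\square$

\stat{Theorem 3.4.}{Let $p$ be any prime, and let $\mu$ be a strict partition with $a\ge1$ parts. If $g>|\hat\mu|$, then $\M_g^{\mu}$ has an irreducible component of codimension $|\mu|$ in $\M_g$, and $\M_g^{\hat\mu}$ contains a transversal curve. The hypothesis holds in each of the following cases:
$$
|\mu|\le2g/3,\qquad g>\mu_1(\mu_1+1)/2,\qquad g>|\mu|+a(a-1)/2 .
$$
In particular, if $g>r(r+1)/2$, then every Ekedahl--Oort type of $p$-rank $g-r$ is the type of a smooth curve of genus $g$ over $\Fb$.}

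\pf
The three cases follow from Proposition 3.2. If $\mu=(1)$, then the stratum is nonempty by \cite{FG}. In this case $N(C)$ is spanned by the square of a differential, so all its curves are transversal. We now assume $\mu\ne(1)$, and put $\nu=\hat\mu$ and $r=\mu_1$.

By Proposition 3.1 there are smooth curves $C_i$ of genus $n_i$ and type $(n_i)$. Join them in a chain by $a-1$ nodes. The result $C$ is a stable curve of genus $r$ and type $\nu$.

Let $\eta_i$ span the line $F^{n_i}H(n_i)\subset H^0(C_i,\Omega)$. The ranks of the iterates of the Hasse--Witt operator are constant on an Ekedahl--Oort stratum. So Lemma 2.1 with $m=n_i$ shows that
$$
\bigoplus_i\eta_i\cdot H^0(C_i,\Omega)\subset N(C).
$$
This subspace has dimension $r$ and maps injectively to $H^0(\tC,\Omega^{\otimes2})$. Hence
$$
K=\{Q\in N(C)\mid Q|_{\tC}=0\}
$$
has dimension at most $|\nu|-r$.

Apply Lemma 2.2 repeatedly. We obtain $|\nu|-r$ pairs $(P,P')$ of smooth points of $C$, all distinct, such that the linear forms $Q\mapsto B_Q(P,P')$ have no common zero on $K$ other than $0$. Glue each pair. The new curve has genus $|\nu|$, and its map $\theta$ is injective on $N(C)$ even modulo the covectors $dt_e$ of the nodes of the chain. So this curve is transversal, and the parameters of those nodes do not vanish identically on $X$. The geometric generic fiber over $X$ is therefore an irreducible transversal curve of genus $|\nu|$ and type $\nu$. By Proposition 3.3, there is a smooth transversal curve $C^*$ of type $\nu$ in every genus $g>|\nu|$.

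Finally, consider the morphism of smooth stacks $\M_g\to{\mathcal Z}_g$. At $C^*$, the inverse image of the point $\nu$ has the same codimension as that point. By the criterion for flatness in terms of fiber dimension, the morphism is flat on a neighborhood $U$ of $C^*$. The image of $U$ is open and contains $\nu$. It also contains $\mu$, since $\mu\subset\nu$. By flatness, $U\cap\M_g^{\mu}$ has pure codimension $|\mu|$. \ $\square$

\medskip\noindent
{\it Remark.}
The type $(a,a-1,\dots,1)$ is its own hull. So there is a smooth transversal curve of $a$-number $a$ whenever $g>a(a+1)/2$. For $p=2$ this is within one of the best possible bound. Indeed, by Lemma 2.1 the space $N(C)$ contains all products of two differentials in the kernel of the Cartier operator. Such a differential is locally $f^2dz$. So the products are squares of regular differentials, and they span a space of dimension at most $g$. Transversality thus requires $g\ge a(a+1)/2$.

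\sect{4. Codimension of the strata}

\sub{4.1. Orders of zeros and poles.}
To control all components of a stratum we reverse the construction and pinch handles. The limit curve may then be reducible, so we have to allow poles.

Let $(C,x)=(C,x_1,\dots,x_n)$ be a smooth stable pointed curve of genus $g$ over $k$. We say that it has {\it codimension} $c$ if the closure of its image in $\M_{g,n}$, taken over $\Fb$, has codimension $c$. For $b\ge1$, let
$$
W_b(C,x)\subset H^0\bigl(C,\Omega(b\,x_1+\cdots+b\,x_n)\bigr)
$$
be the subspace killed by a power of the Cartier operator. Let $I_b(C,x)$ be the space of $Q\in\Sym W_b(C,x)$ with $Q|_C=0$. In families we use the relative Cartier operator $V$, which is linear and commutes with base change. Thus $W_b$ and $I_b$ are defined over any field of definition of $(C,x)$.

The following lemma concerns the deformations of a single differential. For exact differentials, the corresponding moduli spaces are studied in \cite{H}.

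\stat{Lemma 4.1.}{Assume that $(C,x)$ has codimension at most $c$. Then $\dim W_b(C,x)\le c+nb$, and every nonzero $\omega\in W_b(C,x)$ has order at most $6c+4nb$ at each $x_i$.}

\pf
By \cite[Theorem 2.3]{FG}, the $p$-rank of $C$ is at least $g-c$; for $g\le1$ this is clear. So the regular elements of $W_b$ form a space of dimension at most $c$. Hence $s=\dim W_b\le c+nb$.

Suppose that $\omega$ has order $M\ge1$ at $x_1$, and fix a large integer $m$. Let ${\mathcal T}$ be the stack of pointed curves together with a differential which has poles of order at most $b$ at the marked points, is killed by $V^m$, and vanishes to order at least $M$ at the first point. Its dimension at $(C,x,\omega)$ is at least $\dim\M_{g,n}-c$. Let $T$ be its tangent space at this point. The map from $T$ to the tangent space $T_0$ of $\M_{g,n}$ has a kernel of dimension at most $s$.

Let $z$ be a coordinate at $x_1$, and let $S$ be the span of the $z^i$ with $1\le i\le M$ and $p\nmid i$. Then $\dim S\ge M/2$. For $f\in S$, reglue the formal disc at $x_1$ by the vector field $f/\omega$. This gives a first order deformation $\xi_f\in T_0$. The Lie derivative of $\omega$ along this field is $df$. So $\omega$ extends to a differential $\omega_\varepsilon$ on the deformation, which equals $\omega$ away from $x_1$ and $\omega\pm\varepsilon\,df$ on the disc. We have $V^m\omega_\varepsilon=0$, as can be checked away from $x_1$.

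Suppose that $\xi_f$ lies in the image of $T$. Then $\omega$ has another extension, which is killed by $V^m$ and vanishes to order $M$. The two extensions differ by $\varepsilon$ times an element of $W_b$. So $df$ is congruent modulo $z^M$ to an element of $W_b$. The map $f\mapsto df \bmod z^M$ is injective on $S$, so these $f$ form a space of dimension at most $s$.

The image of $T$ therefore has codimension at least $M/2-s$ in $T_0$. This gives
$$
\dim\M_{g,n}-c\le\dim T\le\dim\M_{g,n}-M/2+2s,
$$
and hence $M\le2c+4s\le6c+4nb$. \ $\square$

\medskip
Now let ${\mathcal C}$ be a stable $n$-pointed curve with smooth generic fiber over a complete discrete valuation ring ${\mathcal O}$ with residue field $k$. Let $C_v$ run over the normalizations of the components of the special fiber, each marked by its special points. For a nonzero rational differential $\omega$ on the generic fiber, let $l_v$ be its order along $C_v$. Let $\omega_v\ne0$ be the restriction of $\pi^{-l_v}\omega$ to $C_v$. These are the aspects of $\omega$, as in the theory of limit linear series \cite{EH}.

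\stat{Lemma 4.2.}{For given $c,n,b$ there is an integer $b'\ge b$, independent of $g$ and $p$, with the following property. Assume that the special fiber has at most $c+1$ nodes, and that each pointed curve $C_v$ has codimension at most $c$. If $\omega\ne0$ lies in the space $W_b$ of the generic fiber, then $\omega_v\in W_{b'}(C_v)$ for all $v$.}

\pf
Each $\omega_v$ is killed by a power of $V$. Away from the nodes, its poles lie at the marked points and have order at most $b$. It remains to bound its poles at the nodes.

At a node $zz'=t$, let $z$ be the coordinate on $C_v$ and $z'$ the coordinate on $C_w$. Write $\omega=\sum_{i\in{\mathbb Z}}\alpha_iz^i\,dz/z$. Then
$$
l_v=\min_i{\rm val}(\alpha_i),\qquad l_w=\min_i\left({\rm val}(\alpha_i)+i\,{\rm val}(t)\right).
$$
Let $i_1$ be the least index attaining the first minimum, and $i_2$ the greatest index attaining the second. Then $i_2\le i_1$. The orders of $\omega_v$ and $\omega_w$ at the node are $i_1-1$ and $-i_2-1$.

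Suppose that $\omega_v$ has a pole of order $d\ge2$ there. Then $i_1=1-d<0$. Hence $l_w<l_v$, and $\omega_w$ vanishes to order at least $d-2$ at the node.

Each $C_v$ has at most $n'=n+2c+2$ marked points. Put $b_0=b$ and $b_{j+1}=6c+4n'b_j+2$. List the distinct values of $l_v$ in increasing order, starting with the index $0$. By Lemma 4.1 and induction, $\omega_v\in W_{b_j}(C_v)$ when $l_v$ is the $j$-th value. There are at most $c+2$ components, so $b'=b_{c+1}$ suffices. \ $\square$

\sub{4.2. Independence of products.}
We now show that quadratic relations survive only in large codimension.

\stat{Proposition 4.3.}{For given $c,n\ge0$ and $b\ge1$ there is an integer $g_0(c,n,b)$, independent of $p$, such that $I_b(C,x)=0$ for every smooth $n$-pointed curve of genus $g\ge g_0(c,n,b)$ and codimension at most $c$.}

\pf
We argue by induction on $c$. Take $b'$ from Lemma 4.2. Choose $g_1\ge2$ such that the assertion for $c-1$ and $b'$ holds in every genus at least $g_1$, for curves with at most $n+2c+2$ marked points. For $c=0$ this condition is empty. Put $g_2=(c+2)(g_1+1)$. We prove the following claim.

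\smallskip
{\it If $(C,x)$ has genus $g\ge g_2$ and codimension at most $c$, and $I_b(C,x)\ne0$, then there is an $n$-pointed curve $(C',x')$ of genus $g-1$ and codimension at most $c$ with $\dim I_b(C',x')>\dim I_b(C,x)$.}
\smallskip

By Lemma 4.1, $\dim I_b<(c+nb+1)^2$ for all these curves. So the claim gives the proposition with $g_0=g_2+(c+nb+1)^2$.

Let $Z$ be the closure of $(C,x)$ in $\Mb_{g,n}$. Its image in $\Mb_g$ has dimension greater than $2g-3$. A complete subvariety of the locus of compact type has dimension at most $2g-3$ by \cite[Lemma 2.4]{FG}. Hence $Z$ meets the divisor $\Delta_0$ of curves with a nonseparating node.

Let $Z_1$ be a component of $Z\cap\Delta_0$. It has codimension at most $c+1$ in $\Mb_{g,n}$. Take a stable pointed curve ${\mathcal C}$ over a ring ${\mathcal O}$ as in 4.1, whose generic and special fibers lie over the generic points of $Z$ and $Z_1$. Let $\delta$ be the number of nodes of the special fiber. Then $1\le\delta\le c+1$, and $Z_1$ has codimension at most $c+1-\delta$ in its boundary stratum. Write $W_b$ and $I_b$ for the spaces attached to the generic fiber.

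Assume first that $\delta\ge2$. Then every pointed component $C_v$ has codimension at most $c-1$. One of them has genus at least $(g-c-1)/(c+2)\ge g_1$; fix it. The elements of $W_b$ of nonnegative order along $C_v$ form a lattice $\Lambda$. By Lemma 4.2, restriction embeds $\Lambda/\pi\Lambda$ in $W_{b'}(C_v)$. A primitive element of $I_b\cap\Sym\Lambda$ then restricts to a nonzero element of $I_{b'}(C_v)$. This contradicts the choice of $g_1$.

Therefore $\delta=1$. The special fiber is obtained from a smooth pointed curve $(C',x')$ of genus $g-1$ by gluing two points $P,P'$, and $(C',x',P,P')$ has codimension at most $c$. Define $\Lambda$ as before, using the unique component.

On the neck, $V$ sends $\sum\alpha_iz^i\,dz/z$ to $\sum\alpha_{pi}z^i\,dz/z$, written in the coordinate of the Frobenius twist. It preserves the residue $\alpha_0$, so every element of $\Lambda$ has residue $0$. Hence $\Lambda/\pi\Lambda$ embeds in $W_b(C',x')$. The lattice $I_b\cap\Sym\Lambda$ reduces to a subspace $I\subset I_b(C',x')$ with $\dim I=\dim I_b>0$. Each $Q$ in this lattice has $\Psi(Q)=0$, so Lemma 2.3 gives
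$$
B_Q(P,P')=0\qquad(Q\in I).
$$

Since $I\ne0$ and $g-1\ge g_1$, the curve $(C',x')$ cannot have codimension less than $c$. So its codimension is $c$, and $(P,P')$ is a generic point of $C'\times C'$ over an algebraically closed field of definition of $(C',x')$. The nonzero space $I_b(C',x')$ is defined over that field. By Lemma 2.2 it contains an element $Q$ with $B_Q(P,P')\ne0$. Hence it is strictly larger than $I$, and the claim follows. \ $\square$

\sub{4.3. Stable transversality.}
We combine Proposition 4.3 with the existence theorem.

\stat{Theorem 4.4.}{For every $c\ge1$ there is an integer $g_0(c)$ such that the following hold for all primes $p$ and all $g\ge g_0(c)$.

{\rm (1)} If $|\mu|\le c$, then $\M_g^{\mu}$ is nonempty and of pure codimension $|\mu|$ in $\M_g$. The Torelli map is transversal to $\A_g^{\mu}$ at the generic point of each of its components.

{\rm (2)} If $|\mu|>c$, then every component of $\M_g^{\mu}$ has codimension greater than $c$.

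{\rm (3)} If $a(a+1)/2\le c$, then the locus of curves of $a$-number at least $a$ is nonempty and of pure codimension $a(a+1)/2$. All its generic points have $a$-number $a$ and $p$-rank $g-a$.}

\pf
Put $g_0(c)=\max(2c,\,g_0(c,0,1))$. Let $Z$ be a component of $\M_g^{\mu}$ of codimension at most $c$, and let $C$ be its geometric generic curve. By Proposition 4.3, the map $\theta_C$ is injective on the whole of $\Sym W(C)$. So $C$ is transversal, and $Z$ has codimension $|\mu|$. This proves (2).

Every component of $\M_g^{\mu}$ has codimension at most $|\mu|$, because $\A_g^{\mu}$ is smooth of this codimension. So for $|\mu|\le c$ the argument applies to all components. The stratum is nonempty by Theorem 3.4 (and by \cite{FG} when $\mu$ is empty). This proves (1).

Put $\sigma=(a,a-1,\dots,1)$. A type has at least $a$ parts if and only if it contains $\sigma$. So the locus in (3) is the inverse image of the closure of $\A_g^{\sigma}$, and its components have codimension at most $|\sigma|=a(a+1)/2$. By (1) and (2), the generic type $\mu$ of such a component satisfies $|\mu|\le|\sigma|$, and hence $\mu=\sigma$. The assertion now follows from (1). \ $\square$

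\end{document}
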